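# Nonlinear Anderson delocalized states at large disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** At large disorder, exponentially decaying initial data for the linear random Schrödinger equation have moments that stay bounded for all time. This paper proves that the cubic nonlinear analogue on $\mathbb Z$ is false. Almost surely, there is an exponentially decaying initial datum for which every moment of positive order is unbounded.

## 1. Introduction and the main theorem

We consider the cubic nonlinear random Schrödinger equation on $\mathbb Z$:
$$
i\partial_tu=-\Delta u+\lambda Vu+\delta|u|^2u,\qquad (\Delta u)_x=u_{x+1}+u_{x-1}.\tag{1.1}
$$
The $V_x$ are independent and identically distributed, with a bounded density $g$ supported in $[0,1]$. The equation is globally well posed in $\ell^2$ and conserves mass and energy.

When $\delta=0$ and $\lambda$ is large, dynamical localization holds [1, 2]. With probability one, every exponentially decaying datum satisfies
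$$
\sup_t\sum_x|x|^q|u_x(t)|^2<\infty\qquad\text{for all }q>0.
$$
Whether this survives when $\delta\ne0$ is the basic question of the subject, see [10]. We prove that it does not.

**Theorem 1.1.** *There is $\lambda_0=\lambda_0(g)$ with the following property. For every $\lambda\ge\lambda_0$ and $\delta\neq0$ there is $c>0$ such that, for almost every $V$, equation (1.1) has a solution with $|u_x(0)|\le C_V\lambda^{-|x|}$ and*
$$
\sum_{|x|\ge c\log t_n}|u_x(t_n)|^2\ge\frac{c}{(\log\log t_n)^4}
$$
*along a sequence $t_n\to\infty$. In particular, whenever $0\le q'<q$,*
$$
\limsup_{t\to\infty}\,(\log t)^{-q'}\sum_x|x|^q|u_x(t)|^2=\infty .
$$

**Remark 1.** The datum depends on $V$, and $|\delta|\|u(0)\|_{\ell^2}^2$ is large. We make no claim about typical data, small data or weak disorder. Nor do we prove the power law spreading seen numerically.

### 1.1. About Theorem 1.1

The rigorous results on (1.1) point toward localization. Following the work of Fröhlich, Spencer and Wayne [12] on related models, Bourgain and Wang [6] constructed localized quasi-periodic solutions at large disorder. Liu and Wang [17] did so at arbitrary disorder in one dimension. Localization for long finite times is proved in [8, 20], and a diffusion bound for a spatially decaying nonlinearity in [7].

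Numerical studies, on the other hand, show spreading [11, 18]. Basko [4] argued, without proof, that rare chaotic spots destroy localization by Arnold diffusion. Transfer of energy along a lattice has been proved for chains of pendula with suitably chosen couplings [14, 16].

To our knowledge, Theorem 1.1 gives the first localized solution of (1.1) with an unbounded moment. Neither the Laplacian nor the nonlinearity is modified, and there is no external force.

### 1.2. Ideas of the proof

Four sites carry large amplitudes, of size $A$, and move chaotically. Each chaotic excursion gives the rest of the lattice a kick of size about $e^{-\pi A/4}$. We prescribe the sequence of excursions so that the kicks slowly build a nonlinear bound state in a distant potential well. We then remove this state and start again with a more distant well.

The four sites act as one of Basko's chaotic spots. Steering a system through the symbolic dynamics of a chaotic subsystem is an idea from the study of unbounded energy growth, see Gelfreich and Turaev [13].

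### 1.3. The good potentials

We fix a potential for which the linear evolution decays at nearly the rate $\lambda^{-|x-y|}$, and which has infinitely many isolated record wells. A well at distance $N$ holds a linearly stable bound state of mass about $(\log N)^{-4}$.

### 1.4. Control of a half line

A kick affects nearby sites exponentially more than the well. It also carries an error which is a fixed fraction of its size. We treat all errors as the moves of an opponent, and show that they can be made to cancel at every frequency and on every time scale. This uses the method of Blackwell's approachability theorem [5]. A linear filter then keeps the response exponentially localized, in the spirit of noise shaping for quantized signals [9].

### 1.5. The dimers

All hopping coefficients in (1.1) equal one, so the four sites cannot be isolated by a small coupling. They are separated from the lattice only by their high frequency, which is why the kicks are exponentially small. As in the theory of exponentially small splitting [15, 19], we compute the kicks from singularities in complex time. A boundary value problem in imaginary time makes this computation valid for all real times.

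### 1.6. Organization of the paper

Sect. 2 constructs the good potentials. Sect. 3 proves the cancellation theorem, and sect. 4 makes the linear estimates. Sect. 5 controls the nonlinear equation on a half line. Sects. 6 and 7 analyze the four sites. Sect. 8 proves Theorem 1.1.

## 2. Random Schrödinger operators on the half line

By scaling we may take $|\delta|=1$. The substitution $u_x\mapsto(-1)^xe^{-i\lambda t}\bar u_x$ replaces $(\delta,V)$ by $(-\delta,1-V)$, so we take $\delta=1$. Adding a constant to $V$ only changes the phase of $u$, so we assume $\min\operatorname{supp}g=0$.

In sects. 2–5 we work on $\mathbb N=\{1,2,\dots\}$ with a Dirichlet condition at $0$. Put $\epsilon=1/\lambda$. After rescaling time and amplitude, and a further change of phase, the equation is
$$
i\dot u=Hu+|u|^2u,\qquad H=\epsilon(2-\Delta)+V,\qquad 0\le H\le1+4\epsilon .\tag{2.1}
$$
Set
$$
\eta=2^{-9},\qquad\alpha=1+\eta,\qquad\beta=1-7\eta,\qquad\|u\|_a=\sup_x\epsilon^{-ax}|u_x| .
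$$
We write $\|u\|$ for the $\ell^2$ norm. We take $\epsilon$ so small that $\epsilon^{-\eta}$ exceeds the absolute constants appearing below.

Let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, let $H_N=H_{[1,N]}$, and let $\mu(\Lambda)$ be the lowest eigenvalue of $H_\Lambda$. Define
$$
Q_\Lambda(x,y)=\sup_{|F|\le1}|\langle\delta_x,F(H_\Lambda)\delta_y\rangle| .
$$

**Theorem 2.1** ([1, 2], see also [3, Chaps. 6–7]). *If $\epsilon\le\epsilon_0(g)$, then $\mathbb E\,Q_\Lambda(x,y)\le C\epsilon^{(1-\eta)|x-y|}$ for all intervals $\Lambda\subset\mathbb N$, finite or not.*

The stated rate is obtained by taking the fractional moment exponent close to $1$. By Markov's inequality, with probability tending to one as $C_0\to\infty$, we have for all $\Lambda,x,y$
$$
Q_\Lambda(x,y)\le C_0n^5\epsilon^{(1-\eta)|x-y|}.\tag{2.2}
$$
Here $n=\max\Lambda$ for finite $\Lambda$, and $n=x+y$ for $\Lambda=\mathbb N$.

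Call $N=4^\ell$ a *good scale* if some interval $\Lambda\subset(\eta N,2\eta N]$ of length $\sqrt N$ satisfies
$$
\mu(\Lambda)+\ell^{-4}\le\mu([1,N]\setminus\Lambda).\tag{2.3}
$$

**Lemma 2.2.** *With positive probability there are infinitely many good scales.*

*Proof.* Let $m_\ell$ be the smallest median of $\mu([1,4^\ell])$. It decreases to $0$, because $0\in\operatorname{supp}g$. With probability tending to one, every subinterval of $[1,4^\ell]$ of length $C\ell$ contains a site with $V_x\ge c$. The discrete Poincaré inequality then gives $m_\ell\ge c\ell^{-2}$. Hence $m_\ell-m_{\ell+1}\ge2\ell^{-4}$ for infinitely many $\ell$. Fix such a large $\ell$.

Cover $[1,4N]$ by $O(\sqrt N)$ overlapping intervals of length $\sqrt N$. By the IMS localization formula, one of them has $\mu\le\mu([1,4N])+C/N$. So a given interval $\Lambda$ of this length satisfies $\mu(\Lambda)\le m_\ell-\ell^{-4}$ with probability at least $cN^{-1/2}$.

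Independently, both components of $[1,N]\setminus\Lambda$ have $\mu\ge m_\ell$ with probability at least $1/4$. As $\Lambda$ runs over the $\eta\sqrt N$ intervals tiling $(\eta N,2\eta N]$, the resulting events are disjoint. Thus $N$ is good with probability at least $c\eta$. Fatou's lemma completes the proof. ∎

Call $V$ *good* if it satisfies (2.2) and has infinitely many good scales. We fix $C_0$ so that good potentials have positive probability.

**Lemma 2.3.** *Let $V$ be good and let $N$ be a large good scale. There is a continuous, pointwise nondecreasing family $\Phi=\Phi_\omega\ge0$ on $[1,N]$, for $0\le\omega\le\omega_N$, with $\Phi_0=0$ and $\|\Phi_{\omega_N}\|^2=\ell^{-4}/2$. It satisfies*
$$
L_-\Phi=0,\qquad L_-:=H_N-\omega+\Phi^2\ge0,
$$
*and*
$$
\Phi(x)\le N^6\epsilon^{(1-\eta)\operatorname{dist}(x,\Lambda)},\qquad\text{hence}\qquad\|\Phi\|_\beta\le\epsilon^{-3\eta N}.\tag{2.4}
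$$

*Proof.* Minimize $\langle(H_N-\omega)\Phi,\Phi\rangle+\frac12\sum\Phi^4$ over $\Phi\ge0$. This functional is strictly convex in $\Phi^2$, so the minimizer is unique and continuous in $\omega$. It vanishes when $\omega\le\mu([1,N])$. Otherwise it is a strictly positive null vector of $L_-$, so $L_-\ge0$.

In the latter case $L_+:=L_-+2\Phi^2$ is positive definite with nonpositive off-diagonal entries. Its inverse therefore has nonnegative entries, and $\partial_\omega\Phi=L_+^{-1}\Phi\ge0$.

From $L_-\ge0$ we get $\omega\le\mu([1,N])+\|\Phi\|^2$. So $\|\Phi\|^2$ reaches $\ell^{-4}/2$ at some $\omega_N\le\mu(\Lambda)+\ell^{-4}/2$.

Let $\Lambda'$ be a component of $[1,N]\setminus\Lambda$, and let $y$ be its endpoint next to $\Lambda$. On $\Lambda'$ we have $(H_{\Lambda'}-\omega)\Phi\le\delta_y$. By (2.3), the inverse of $H_{\Lambda'}-\omega$ has nonnegative entries and norm at most $2\ell^4$. Hence $\Phi(x)\le2\ell^4Q_{\Lambda'}(x,y)$, and (2.2) gives (2.4). ∎

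## 3. A cancellation theorem

Let $\kappa(j)=\kappa_0(1+|j|)^{-3}$, normalized so that $\sum_{j\in\mathbb Z}\kappa(j)=1$. Consider the following game. In round $n$ a player chooses $q_n\in\mathbb R^2$ with $|q_n|\le1$. An opponent then chooses a sequence $c_n:\mathbb Z\to\mathbb R^2$ with $|c_n(m)|\le\frac12\kappa(m-n)$. Both know all earlier moves. For an interval $I$ put
$$
e_I=\sum_{n\in I}(q_n\delta_n+c_n),\qquad\hat e_I(E)=\sum_me_I(m)e^{-imE}.
$$

**Theorem 3.1.** *For any finite number of rounds, the player can ensure that*
$$
\sup_E|\hat e_I(E)|\le C|I|^{63/64}
$$
*for every interval $I$ of rounds. The constant $C$ is absolute.*

*Proof.* For a bounded sequence $y:\mathbb Z\to\mathbb R^2$ define
$$
|y|_I=\langle\kappa*1_I,|y|\rangle,\qquad\Theta_I(y)=\langle1_I-\kappa*1_I,|y|\rangle,\qquad\mathcal P_I(y)=\langle y,e_I\rangle-\Theta_I(y).
$$
All three are additive in $I$. Since $\sum|j|\kappa(j)<\infty$,
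$$
|\Theta_I(y)-\Theta_I(y')|\le C\|y-y'\|_{\ell^\infty}.\tag{3.1}
$$
Checking one round at a time, we see that $\mathcal P_I(y)\le\frac32|y|_I$ for all moves. The choice $q_n=\operatorname{sgn}y_n:=y_n/|y_n|$, with $\operatorname{sgn}0=0$, ensures $\mathcal P_I(y)\ge\frac12|y|_I$.

Let $W_0$ be a large integer and $W_{l+1}=W_l^2$. We prove the following by induction on $l$.

*Claim.* Given $y$ and an interval $I$ of length $W_l$, the player can ensure that
$$
\mathcal P_I(y)\ge W_l^{-1/8}|y|_I,\qquad\|\hat e_{I'}\|_{L^4}\le CW_j^{11/16},
$$
for $1\le j\le l$ and every $I'$ in the partition of $I$ into consecutive intervals of length $W_j$.

The case $l=0$ was just checked. Put $M=W_l$ and $a=M^{-1/8}$, and split an interval $I$ of length $M^2$ into $I_1,\dots,I_M$. We may assume $y\ne0$ and normalize $|y|_I=M^{11/4}$. Put
$$
\sigma_i=a(\kappa*1_{I_i})\operatorname{sgn}y,\qquad S_i=\sum_{j\le i}(e_{I_j}-\sigma_j).
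$$
Let $z_i$ be the gradient of $S\mapsto\frac12\|\hat S\|_{L^4}^2$ at $S_i$. Then $\|z_i\|_{\ell^\infty}\le\|\hat S_i\|_{L^4}$. The second derivative of this function in a direction $e$ is at most $3\|\hat e\|^2_{L^4}$.

On $I_i$, use the strategy of the Claim with $y'=y-z_{i-1}$. It gives $\mathcal P_{I_i}(y')\ge a|y'|_{I_i}\ge\langle y',\sigma_i\rangle$. By (3.1),
$$
\langle z_{i-1},e_{I_i}-\sigma_i\rangle\le\mathcal P_{I_i}(y)-a|y|_{I_i}+Cs,\qquad s:=\max_j\|\hat S_j\|_{L^4}.
$$
By Hausdorff–Young, $\|\hat e_{I_i}-\hat\sigma_i\|_{L^4}\le CM^{3/4}$. Summing the Taylor expansions,
$$
\tfrac12\|\hat S_i\|^2_{L^4}\le\sum_{j\le i}\big(\mathcal P_{I_j}(y)-a|y|_{I_j}\big)+CMs+CM^{5/2}.\tag{3.2}
$$
The sum is at most $\frac32M^{11/4}$, so $s\le CM^{11/8}$. Taking $i=M$ in (3.2) now gives
$$
\mathcal P_I(y)\ge(a-CM^{-1/4})|y|_I\ge M^{-1/4}|y|_I .
$$
Also $\|\hat e_I\|_{L^4}\le s+CaM^{3/2}\le CM^{11/8}$. This proves the Claim.

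Up to an error $O(1)$, $\hat e_{I'}$ is a trigonometric polynomial with $3W_j$ consecutive frequencies. Nikolskii's inequality gives $\sup|\hat e_{I'}|\le CW_j^{15/16}$. If $W_{j+1}\le|I|<W_{j+2}$ with $j\ge1$, splitting $I$ into such blocks and two ends gives
$$
\sup|\hat e_I|\le C|I|W_j^{-1/16}+CW_j\le C|I|^{63/64}.
$$
Shorter intervals are trivial. ∎

## 4. The linearized equation

Fix a good $V$, a large good scale $N$, and $\Phi=\Phi_\omega$. In the frame rotating with frequency $\omega$, the linearization of (2.1) on $[1,N]$ is
$$
\mathcal Lv=-i(H_N-\omega)v-i\Phi^2(2v+\bar v),\qquad\text{that is,}\qquad\mathcal L=\begin{pmatrix}0&L_-\\-L_+&0\end{pmatrix}.
$$
We regard $\mathcal L$ as a real $2N\times2N$ matrix. Its norm is at most $3/2$. Let $\iota_x:\mathbb R^2\to\mathbb R^{2N}$ be the inclusion at site $x$, and let $J$ be multiplication by $i$ on $\mathbb R^2$. With $\iota_0=\iota_{N+1}=0$,
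$$
\mathcal L\iota_x=\iota_xa_x+\epsilon(\iota_{x+1}+\iota_{x-1})J,\qquad|a_x|\le3/2.\tag{4.1}
$$

### 4.1. Preparations

For $D\le N$ let $\mathcal L_D$ be the restriction to $[1,D]$, and put
$$
G_D(\zeta)=(\zeta-\mathcal L_D)^{-1},\qquad p_D(\zeta)=\det(\zeta-\mathcal L_D).
$$
The flow of $\mathcal L_D$ conserves the nonnegative form $\langle L_+\operatorname{Re}v,\operatorname{Re}v\rangle+\langle L_-\operatorname{Im}v,\operatorname{Im}v\rangle$, which controls $\|\dot v\|^2$. Hence $\|e^{t\mathcal L_D}\|\le1+C|t|$. In particular, the zeros of $p_D$ lie in $i[-\frac32,\frac32]$.

For a small $\Gamma>0$ put
$$
\Gamma_D=\Gamma D^{-256},\qquad B_D(\zeta)=\frac{p_D(\zeta)}{p_D(\zeta+\Gamma_D)},\qquad B_0=1,\qquad\Pi=B_1\cdots B_N .
$$
Let $\gamma_D$ be the boundary of the rectangle $-1\le\operatorname{Re}\zeta\le-\Gamma_D/2$, $|\operatorname{Im}\zeta|\le2$. It encloses the poles of $B_1,\dots,B_D$.

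On the right side of $\gamma_D$, each factor $(\zeta-\zeta_i)/(\zeta+\Gamma_j-\zeta_i)$ of $B_j$, $j\le D$, has modulus at most one. On the other three sides, and on $|\zeta|=10$, we have $|B_j-1|\le Cj\Gamma_j$. So any product of distinct $B_j$ with $j\le D$ is bounded by $2$ on $\gamma_D$, and $|\Pi^{\pm1}|\le2$ on $|\zeta|=10$.

**Lemma 4.1.** *If $D\le D'\le N$ and $\zeta\in\gamma_{D'}$, then*
$$
|\iota_x^TG_D(\zeta)B_D(\zeta)\iota_y|\le C\epsilon^{|x-y|-3\eta D},\qquad C=C(\epsilon,C_0,\Gamma).
$$

*Proof.* We have $G_DB_D=\operatorname{adj}(\zeta-\mathcal L_D)/p_D(\zeta+\Gamma_D)$. Conjugating by $\operatorname{diag}(\epsilon^{\pm x})$ leaves all entries bounded. By Hadamard's inequality, the $(x,y)$ block of the adjugate is therefore at most $C^D\epsilon^{|x-y|}$, with $C$ absolute.

Off the right side of $\gamma_{D'}$ the denominator is at least $4^{-D}$. It remains to bound $p_D(\zeta)$ from below when $\operatorname{Re}\zeta\ge\Gamma_D/2$. There $\|G_D\|\le C\Gamma_D^{-2}$.

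Let $p_D^0$ be the same determinant with $\Phi=0$. It is a product of two determinants $\det(H_D-z)$, up to sign, with $|\operatorname{Im}z|\ge\Gamma_D/2$. By Cramer's rule and (2.2),
$$
|\det(H_D-z)|=\frac{\epsilon^{D-1}}{|(H_D-z)^{-1}(1,D)|}\ge\frac{\Gamma_D\,\epsilon^{\eta D}}{2C_0D^5}.
$$
Hadamard's inequality also gives
$$
|p^0_D/p_D|\le\prod_{x\le D}\big(1+3\Phi(x)^2\|G_D\|\big)^2 .
$$
By (2.4), all factors are $1+o(1)$ as $N\to\infty$, except at most $3\sqrt N$ of them. These are at most $N^C$ and occur only if $D\ge\eta N/2$. The product is thus at most $2^D$, and the lemma follows. ∎

### 4.2. A filter

**Proposition 4.2.** *Given $\theta>0$, there are $\Gamma$ and $C_1$ such that the following holds for all large good $N$ and all $\omega\in[0,\omega_N]$. There are real matrix functions $\mathcal K(t),\mathcal C(t)$ and a real $2\times2N$ matrix polynomial $P$ with these properties.*

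1. *$\mathcal K(0)=1$ and $\dot{\mathcal K}=\mathcal L\mathcal K+\iota_1\mathcal C$.*
2. *$P\iota_1=1$, and $|P(\zeta)d|\le C\|d\|_\alpha$ for $|\zeta|\le5$, with $C$ absolute.*
3. *Let vectors $e_m$, indexed by an interval $I$, satisfy $|P(\zeta)e_m|\le2$ for $|\zeta|\le5$. Suppose that*
$$
\Big|\sum_{m\in I'}e^{-imE}P(iE)e_m\Big|\le C|I'|^{63/64}\tag{4.2}
$$
*for $|E|\le2$ and all intervals $I'\subset I$, with the constant of Theorem 3.1. Then for $t\ge t_*:=\max I$,*
$$
\Big|\sum_m\mathcal C(t-m)e_m\Big|\le\theta e^{-\Gamma_N(t-t_*)/2},\qquad\Big\|\sum_m\mathcal K(t-m)e_m\Big\|_\beta\le C_1e^{-\Gamma_N(t-t_*)/2}.
$$

*Proof.* Define $2\times2$ matrix polynomials by $R_0=0$, $R_1=1$ and
$$
R_{x+1}(\zeta)=\epsilon^{-1}R_x(\zeta)(\zeta-a_x)J^{-1}-R_{x-1}(\zeta).
$$
Then $|R_x|\le(13/\epsilon)^{x-1}$ for $|\zeta|\le10$. Put $R=(R_1,\dots,R_N)$. By (4.1) and induction on $x$,
$$
\frac1{2\pi i}\oint_{|\zeta|=4}G_N\iota_1R\,d\zeta=1.
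$$
Let $P$ be the polynomial part of $R/\Pi$ at infinity. Cauchy's formula on $|\zeta|=10$ gives (2). Define
$$
\mathcal K(t)=\frac1{2\pi i}\oint_{|\zeta|=4}e^{\zeta t}G_N\iota_1\Pi P\,d\zeta,\qquad\mathcal C(t)=\frac1{2\pi i}\oint_{|\zeta|=4}e^{\zeta t}\Pi P\,d\zeta .
$$
Since $\Pi P-R=O(1/\zeta)$ at infinity, (1) follows.

For (3), put $S(\zeta)=\sum_me^{\zeta(t_*-m)}P(\zeta)e_m$. The remaining factor $e^{\zeta(t-t_*)}$ gives the stated decay on every $\gamma_D$. On these contours $|S|\le C/|\operatorname{Re}\zeta|$.

On the right side of $\gamma_D$, replacing $P(\zeta)$ by $P(i\operatorname{Im}\zeta)$ changes $S$ by $O(1)$. Summation by parts and (4.2) then give $|S|\le C\Gamma_D^{-63/64}$. On that side $|B_D-1|\le\sum_i\Gamma_D/|\zeta+\Gamma_D-\zeta_i|$. Therefore
$$
\oint_{\gamma_D}|B_D-1||S||d\zeta|\le CD\,\Gamma_D^{1/64}\log(1/\Gamma_D).\tag{4.3}
$$
The sum of these bounds over $D$ tends to zero with $\Gamma$. Write $\Pi=1+\sum_D(B_D-1)B_1\cdots B_{D-1}$ and move the $D$th term to $\gamma_D$. This proves the bound for $\mathcal C$ when $\Gamma$ is small.

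For $\mathcal K$, write $G_N\iota_1=\sum_DX_D$, where $X_1=G_1\iota_1$ and, by the resolvent identity,
$$
X_D=G_D\iota_1-G_{D-1}\iota_1=\epsilon\,G_D\iota_DJ\iota_{D-1}^TG_{D-1}\iota_1 .
$$
The function $F_D=X_DB_{D-1}B_D$ is supported in $[1,D]$. By Lemma 4.1, on $\gamma_{D'}$ with $D'\ge D$,
$$
|\iota_x^TF_D|\le C\epsilon^{2D-x-6\eta D}.
$$
Expand
$$
X_D\Pi=F_D\prod_{j\le D-2}B_j\,\Big(1+\sum_{D'>D}(B_{D'}-1)\prod_{D<j<D'}B_j\Big).
$$
Integrate the first term on $\gamma_D$ and the others on $\gamma_{D'}$, using (4.3). At site $x$ the total is at most
$$
C\sum_{D\ge x}\Gamma_D^{-1}\epsilon^{2D-x-6\eta D}\le C_1\epsilon^{\beta x}.\qquad∎
$$

## 5. The nonlinear analysis

Let $\Psi$ be the time one map of (2.1). Consider the game
$$
u^0=0,\qquad u^{n+1}=\Psi(u^n)+\rho\,(q_{n+1}\delta_1+d_{n+1}).\tag{5.1}
$$
The player chooses $q_{n+1}\in\mathbb C$ with $|q_{n+1}|\le1$, knowing $u^0,\dots,u^n$. The opponent then chooses $d_{n+1}$ with $\|d_{n+1}\|_\alpha\le\theta_1$.

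**Theorem 5.1.** *There are $\theta_1,\rho_1,C,c>0$, depending only on $\epsilon$ and $C_0$, with the following property. For good $V$ and $0<\rho\le\rho_1$, the player can ensure that $\|u^n\|\le C\rho$ for all $n$, and that*
$$
\sum_{x\ge c\log n}|u^n_x|^2\ge c(\log\log n)^{-4}
$$
*for infinitely many $n$.*

*Proof.* **The constants.** Fix a smooth even function $\varphi$, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. By Proposition 4.2(2), there is an absolute $\theta_2>0$ such that $\|d\|_\alpha\le\theta_2$ has two consequences:

- $|P(\zeta)d|\le1$ for $|\zeta|\le5$;
- $e^{-imE}\varphi(E)P(iE)d$ is the Fourier transform of a legal move of the opponent in round $m$ of sect. 3.

Put $\theta_1=\theta_2/4$. The constant $\theta$ of Proposition 4.2 will be chosen small in terms of $\epsilon$, which fixes $\Gamma$ and $C_1$. Then $\rho_1$ will be chosen small.

**The stages.** Suppose a stage begins at a state $u^*$ with $\|u^*\|_{3/4}\le5C_1\rho$. We reset the clock to zero. The norm $\|u^*\|_\alpha$ is finite, because only finitely many rounds have been played. By (2.2), $w_0(t)=e^{-itH}u^*$ satisfies
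$$
\|w_0(t)\|_{2/3}\le C\rho,\qquad\|w_0(t)\|_\beta\le C(u^*).
$$
Choose a good scale $N$ which is very large in terms of $\rho$, $u^*$ and the time already elapsed. Below, $o(1)$ refers to $N\to\infty$.

Put $\tau=\epsilon^{9\eta N}$. Divide time into pieces of length $\lceil1/\Gamma_N\rceil$. On each piece, $\omega$ and $\Phi=\Phi_\omega$ are constant.

During the first $\lceil1/\tau\rceil$ pieces we take $\omega=0$, and let a function $\chi(t)$ decrease linearly from $1$ to $0$. Afterwards $\chi=0$, and $\omega$ rises to $\omega_N$ and returns to $0$. It does so in steps that change the increasing function
$$
\omega+\sum_x\epsilon^{-\alpha x}\Phi_\omega(x)
$$
by at most $\tau$. By (2.4), this can be done in total time at most $\epsilon^{-21\eta N}$. Note that $\chi\Phi=0$ throughout.

**The ansatz.** Let $\mathcal L_j,\mathcal K_j,\mathcal C_j$ belong to the $j$th piece, and put $\vartheta(t)=\int_0^t\omega$. Define
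$$
U=e^{-i\vartheta}(\Phi+v)+\chi w_0+w_1,\qquad v=\sum_jv^j,\qquad v^j(t)=\rho\sum_m\mathcal K_j(t-m)e_m .
$$
The last sum is over the integers $1\le m\le t$ in piece $j$. Define $c^j$ in the same way, with $\mathcal C_j$ in place of $\mathcal K_j$. The function $w_1$ starts at $0$, and between integer times it solves
$$
\dot w_1=-iHw_1+i\epsilon e^{-i\vartheta}(\Phi+v)_N\,\delta_{N+1}-\dot\chi1_{x>N}w_0 .
$$
At each integer time $m\ge1$, the vector $e_m$ on $[1,N]$ and a jump of $w_1$ on $(N,\infty)$ are defined by requiring $U(m)=u^m$. Explicitly, write
$$
u^m-U(m-0)-e^{-i\vartheta(m)}\big(\Phi(m)-\Phi(m-0)\big)=\rho\,(q_m\delta_1+d'_m).\tag{5.2}
$$
Then $e_m=e^{i\vartheta(m)}1_{x\le N}(q_m\delta_1+d_m')$, and $w_1$ jumps by $\rho1_{x>N}d_m'$.

On each piece the player chooses $e^{i\vartheta(m)}q_m$ by Theorem 3.1. The opponent's move there is the one associated above with $e^{i\vartheta(m)}1_{x\le N}d'_m$.

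**The induction.** We show that $\|d_m'\|_\alpha\le\theta_2$ for all $m$. Assume this up to time $m-1$. Then all moves so far are legal, and (4.2) holds on each piece. Summing Proposition 4.2(3) over the pieces, we get for $t<m$
$$
\|v\|_\beta\le4C_1\rho,\qquad\sum_j|c^j|\le4\theta\rho .
$$
The sources of $w_1$ are supported on sites $y>N$, and have size at most $\epsilon^{-4\eta N+\beta y}$ per unit time. By (2.2) and the bound on the length of the stage,
$$
|w_1(t,x)|\le\epsilon^{0.9\max(x,N)}.\tag{5.3}
$$
Let $t$ lie in piece $j'$. A direct computation gives
$$
\begin{aligned}
\dot U+iHU+i|U|^2U={}&e^{-i\vartheta}\sum_j\big[(\mathcal L_j-\mathcal L_{j'})v^j+\iota_1c^j\big]+\dot\chi1_{x\le N}w_0\\
&+O\big(|v|^2+|w_0|^2+|w_1|^2+\Phi|w_1|\big),
\end{aligned}
$$
where the last bound is pointwise. We estimate the right side in $\|\cdot\|_\alpha$.

The operator $\mathcal L_j-\mathcal L_{j'}$ acts site by site and has norm at most $C|j-j'|\tau$, while $v^j$ decays exponentially in $j'-j$. On $[1,N]$ we have $\|\cdot\|_\alpha\le\epsilon^{-8\eta N}\|\cdot\|_\beta$. So these terms are $o(1)$, and so is the term with $\dot\chi$. The terms $|v|^2$ and $|w_0|^2$ are $O(\rho^2)$. The terms with $w_1$ are $o(1)$ by (5.3) and (2.4).

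The total is at most $4\theta\epsilon^{-\alpha}\rho+C\rho^2+o(1)$. The operator $H$ is bounded for $\|\cdot\|_\alpha$, and the nonlinearity acts site by site. Gronwall's inequality therefore gives
$$
\|\Psi(u^{m-1})-U(m-0)\|_\alpha\le C(\epsilon)\big(\theta\rho+C\rho^2+o(1)\big).
$$
The jump of $\Phi$ has $\alpha$-norm at most $\tau$. Choose $\theta$ small, then $\rho_1$ small, then $N$ large. Then (5.1) and (5.2) give $\|d_m'\|_\alpha\le\theta_2$, which closes the induction.

**Conclusion.** Throughout the stage $\|u^m\|\le C\rho$. At its end $\Phi=\chi=0$, so $\|u^m\|_{3/4}\le4C_1\rho+o(1)$ and a new stage can begin.

When $\omega=\omega_N$, the mass on $x\ge\eta N/2$ is at least $\ell^{-4}/4$, by (2.4) and (5.3). The total elapsed time $n$ then satisfies $\log n\asymp N=4^\ell$. ∎

## 6. Two dimers in complex time

We return to (1.1) with $\delta=1$. Let $A\in\frac32+2\mathbb N$ be large. Constants may now depend on $\lambda$, but not on $A$ or $V$.

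Put $\mathcal G=\{\pm1,\pm2\}$ and $\mathcal B=\mathbb Z\setminus\mathcal G$, so that $\mathcal B$ consists of two half lines and the site $0$. Assume $\lambda V_x\le A^{-10}$ on $\mathcal G$. Let $H_{\mathcal B}$ be the restriction of $-\Delta+\lambda V$. Then
$$
i\dot u_{\mathcal B}=H_{\mathcal B}u_{\mathcal B}+|u_{\mathcal B}|^2u_{\mathcal B}-Tu_{\mathcal G},\qquad Tu_{\mathcal G}=u_{-2}\delta_{-3}+(u_{-1}+u_1)\delta_0+u_2\delta_3 .\tag{6.1}
$$
On $\mathcal B$ we write $\|u\|_\alpha=\sup_x\lambda^{\alpha|x|}|u_x|$.

### 6.1. The reference solutions

The left dimer is $(u_+,u_-)=(u_{-2},u_{-1})$, and the right dimer is $(u_+,u_-)=(u_2,u_1)$. Each solves
$$
i\dot u_\pm=-u_\mp+|u_\pm|^2u_\pm+k_\pm,
$$
where $-k_\pm$ is the value of $u$ at the adjacent site of $\mathcal B$. The potential adds constants of size $A^{-10}$ to the frequencies. These are smaller than the other errors below, and we do not display them.

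Write $u_\pm=\pm\sqrt{I\pm p}\,e^{-i(\vartheta\pm\phi/2)}$, identifying $(\phi+2\pi,\vartheta+\pi)$ with $(\phi,\vartheta)$. When $k=0$,
$$
\dot\phi=2p-\frac{2p\cos\phi}{\sqrt{I^2-p^2}},\qquad\dot p=2\sqrt{I^2-p^2}\sin\phi,\qquad\dot I=0,\qquad\dot\vartheta=I+\frac{I\cos\phi}{\sqrt{I^2-p^2}}.\tag{6.2}
$$
The forcing adds $2\operatorname{Im}(\bar u_\pm k_\pm)$ to the derivative of $I\pm p$. It adds $\operatorname{Re}(\bar u_\pm k_\pm)/(I\pm p)$ to the derivative of $\vartheta\pm\phi/2$.

Put $\hat p=p/A$ and $\hat I=(I-A^2)/A$. Let $X$ denote the coordinates $(\phi,\hat p,\hat I,\vartheta)$ of both dimers.

The free dimer has the *saddle* $u_\pm=\pm\sqrt I\,e^{-i(I+1)t}$. With $b=\sqrt{I-1}$, it also has two *loops* homoclinic to the saddle:
$$
u_\pm=e^{-i(I+1)t}\big[\varsigma b\operatorname{sech}2bt\pm(1-ib\tanh2bt)\big],\qquad\varsigma\in\{1,-1\}.\tag{6.3}
$$
These are checked by substitution. Along them
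$$
p=2\varsigma b\operatorname{sech}2bt,\qquad2\sqrt{I^2-p^2}\cos\phi=2I-p^2 .
$$
The nearest poles are at $\pm i\pi/(4b)$. At the lower pole the bracket in (6.3) has residue $i(\varsigma\mp1)/2$. So exactly one of $u_+,u_-$ is singular there, and $\varsigma$ decides which.

A *reference solution* consists of a saddle or a loop for each dimer, with arbitrary real time shifts and phases, and with
$$
I_L=A^2+A,\qquad I_R=A^2-A .
$$

### 6.2. Continuation to a vertical segment

In complex time we replace $\bar u$ by an independent unknown $\tilde u$. Fix a large constant $K_0$ and put
$$
y=\frac\pi{4A}-\frac{K_0}{A^2},\qquad\sigma=A^2y .
$$
On a segment $t+ir$, $|r|\le y$, write
$$
U=e^{-A^2r}u,\qquad\tilde U=e^{A^2r}\tilde u,\qquad\varpi(r)=e^{-A^2(y-|r|)/2}.
$$
Let $d=d(r)$ be the smaller of $1/A$ and the distance from $t+ir$ to the poles of the reference solution under consideration. Then $d\ge A^{-2}$, $d$ is nonincreasing in $|r|$, and
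$$
d(r')\le(1+A^2|r-r'|)\,d(r).\tag{6.4}
$$
Along the reference solution,
$$
|U_\pm|+|\tilde U_\pm|+|p|\le C/d,\qquad|e^{\pm i\phi}|\le C(Ad)^{-2}.
$$
We choose $K_0$ so that $|p|\le I/4$. Let $|k|$ denote the largest of $e^{-A^2r}|k_\pm|$ and $e^{A^2r}|\tilde k_\pm|$.

**Lemma 6.1.** *Suppose that the complex coordinates $(\phi,\hat p,\hat I,\vartheta)$ of a dimer at $r=0$ are within $A^{-3/2}$ of those of a reference solution, and that $\int|k|\,dr\le A^{-5/3}$. Then the solution exists for $|r|\le y$, and*
$$
|U_\pm-U_\pm^{\rm ref}|\le CA^{-5/2}d^{-2}.\tag{6.5}
$$
*Changing the forcing within this class by at most $\nu\varpi(r)$ changes $U_\pm$ by at most $C\nu\varpi(r)$. The same holds for $\tilde U_\pm$.*

*Proof.* Measure variations by $Y=(\delta\phi,\,d\,\delta p,\,d\,\delta I,\,\delta\vartheta)$, and linearize (6.2) along the reference solution. Where $d=1/A$, all coefficients in these variables are $O(A)$.

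Where $d<1/A$, let $s$ be the complex displacement from the pole, so that $|s|=d$. There $2I-p^2=s^{-2}+O(A^2)$. Using the bounds on $p$ and $e^{\pm i\phi}$, the linearized equations become
$$
\frac{d}{dt}\begin{pmatrix}\delta\phi\\s\,\delta p\end{pmatrix}=\frac1s\begin{pmatrix}0&2\\1&1\end{pmatrix}\begin{pmatrix}\delta\phi\\s\,\delta p\end{pmatrix},\qquad\delta\dot I=0,\qquad\delta\dot\vartheta=\delta I,
$$
up to errors $O(A+A^{-2}d^{-2})|Y|$. The coefficient of these errors has bounded integral over the segment.

The matrix has eigenvalues $2$ and $-1$. Also $|r-r'|\le d(r')$ when $r'$ lies between $0$ and $r$. By Gronwall's inequality, the propagator for $Y$ from $r'$ to $r$ has norm at most $Cd(r')/d(r)$.

The forcing contributes $O(|k|)$ to the equation for $Y$, and the nonlinear terms are $O(|Y|^2/d)$. A continuity argument gives
$$
|Y(r)|\le\frac C{d(r)}\Big(A^{-5/2}+\int d(r')|k|\,dr'\Big)\le\frac{CA^{-5/2}}{d(r)}.
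$$
The argument closes because this bound implies $\int|Y|d^{-1}dr\le CA^{-1/2}$. Since $|\delta U_\pm|\le C|Y|/d$, we obtain (6.5).

The same integrability shows that the propagator bound holds along the perturbed solution. By (6.4), a change $\nu\varpi$ in the forcing therefore changes $Y$ by at most $C\nu\varpi/A^2$. ∎

From now on $d$ is the smaller of the two functions belonging to the two dimers. On the segment, (6.1) reads
$$
\begin{aligned}
\partial_rU_{\mathcal B}&=(H_{\mathcal B}-A^2)U_{\mathcal B}+\tilde U_{\mathcal B}U_{\mathcal B}^2-TU_{\mathcal G},\\
-\partial_r\tilde U_{\mathcal B}&=(H_{\mathcal B}-A^2)\tilde U_{\mathcal B}+U_{\mathcal B}\tilde U_{\mathcal B}^2-T\tilde U_{\mathcal G}.
\end{aligned}\tag{6.6}
$$
The first equation is strongly damped upward, and the second downward. We accordingly prescribe
$$
X\text{ at }r=0,\qquad U_{\mathcal B}(-y)=Z,\qquad\tilde U_{\mathcal B}(y)=\tilde Z .\tag{6.7}
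$$

**Lemma 6.2.** *Let $X$ be within $A^{-3/2}$ of a reference value, and let $\|Z\|,\|\tilde Z\|\le A^{1/4}$. For a large constant $K$, problem (6.7) has a unique solution with*
$$
\|U_{\mathcal B}\|+\|\tilde U_{\mathcal B}\|\le K\big(A^{-2}d^{-1}+A^{1/4}\varpi\big).\tag{6.8}
$$
*It is holomorphic in the data, and satisfies (6.5), as well as (6.8) with $K/2$. Moreover*
$$
U_{\mathcal B}(0)=\mathcal Y(X)+O(e^{-cA}),\qquad\mathcal Y(X)=-A^{-2}Tu_{\mathcal G}+O(A^{-2}).\tag{6.9}
$$
*Here $\mathcal Y$ commutes with phase rotations and is holomorphic on a complex neighborhood, of fixed size, of the reference values.*

*Proof.* Given $(U_{\mathcal B},\tilde U_{\mathcal B})$ satisfying (6.8), we have $\int|k|\le CKA^{-7/4}$. Solve for the dimers by Lemma 6.1. Then update $U_{\mathcal B}$ and $\tilde U_{\mathcal B}$ by Duhamel's formula for (6.6), starting from $-y$ and $y$ respectively.

The kernels have norm at most $e^{-0.9A^2|r-r'|}$. By (6.4), the source $TU_{\mathcal G}$ contributes $O(A^{-2}d^{-1})$. The end data contribute $O(A^{1/4}\varpi)$. The cubic terms contribute $O(A^{-3/2})$ times the right side of (6.8). So the new pair satisfies (6.8) with $K/2$.

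By the last part of Lemma 6.1, this map contracts the norm $\sup_r\|\cdot\|/\varpi$ by a factor $O(A^{-3/2})$. This gives existence, uniqueness and holomorphy. It also shows that a change in the end data changes the solution at height $r$ by at most $C\varpi(r)$ times as much.

The same argument works on a segment of height $c/A$, with $c$ small and $d\equiv1/A$, for $X$ in a fixed complex neighborhood of the reference values. On that segment the dimer equations are regular in the variables $X$ and $Ar$, once the uniform rotation is removed. Let $\mathcal Y(X)$ be the value of $U_{\mathcal B}(0)$ for this shorter problem with zero end data. Since $|\partial_rU_{\mathcal G}|\le CA^2$ there, Duhamel's formula gives the expansion of $\mathcal Y$.

The solution on the long segment solves the shorter problem with end data of size $O(1/A)$. So the two values at $r=0$ differ by $O(e^{-cA})$. ∎

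### 6.3. The equation for the radiation

Let $\mathcal S(z)$ be the value at time $-iy$ of the solution of
$$
\dot z=-iH_{\mathcal B}z-ie^{-2\sigma}|z|^2z\tag{6.10}
$$
with initial value $z$. For $\|z\|\le A$ we have $D\mathcal S=1+O(1/A)$, both on $\ell^2$ and for $\|\cdot\|_\alpha$.

Let $\mathcal D$ be the set of pairs $(X,z)$ with $X$ real and within $A^{-8/5}$ of a reference value, and $\|z\|\le A^{1/5}$. For such a pair, solve (6.7) with $Z=\mathcal S(z)$ and $\tilde Z=\bar Z$. By uniqueness $\tilde U(r)=\overline{U(-r)}$. So the value at $r=0$ is an ordinary state $u(X,z)\in\ell^2(\mathbb Z)$.

**Proposition 6.3.** *We have $\|u_{\mathcal B}(X,z)-e^{-\sigma}z\|_\alpha\le C/A$. A solution of (1.1) starting at $u(X,z)$ keeps this form as long as $(X,z)$ stays in $\mathcal D$, and*
$$
\dot z=-iH_{\mathcal B}z-ie^{-2\sigma}|z|^2z+f+f_1,\qquad f=ie^\sigma Tu_{\mathcal G}(t-iy).\tag{6.11}
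$$
*Here $f,f_1$ are functions of $(X,z)$ and, with $d=d(-y)$,*
$$
|f|\le Cd^{-1},\qquad\|f_1\|_\alpha\le C(Ad)^{-1},\qquad|f-f^{\rm ref}|\le CA^{-5/2}d^{-2}.\tag{6.12}
$$
*The $X$-derivatives of $f+f_1$ have $\alpha$-norm at most $A^C$. Its $z$-derivative, from $\ell^2$ to $\|\cdot\|_\alpha$, has norm at most $C(A^{-5/2}d^{-2}+A^{-1}d^{-1})$. The error $O(e^{-cA})$ in (6.9) is also $O(e^{-cA})$ in $C^1$.*

*Proof.* Let $(U^0,\tilde U^0)$ come from the solution of (6.1) with $T=0$ and initial value $e^{-\sigma}z$. It solves (6.6) with $T=0$ and has the same end data. Subtract the two Duhamel formulas. Since $H_{\mathcal B}$ is bounded for $\|\cdot\|_\alpha$ and the nonlinearity acts site by site,
$$
\|U_{\mathcal B}-U^0\|_\alpha+\|\tilde U_{\mathcal B}-\tilde U^0\|_\alpha\le CA^{-2}d^{-1}.\tag{6.13}
$$
At $r=0$ this is the first assertion.

The solution of (1.1) is holomorphic near the segment. Its restrictions to nearby vertical segments satisfy (6.8), because (6.8) holds with $K/2$. By uniqueness it has the form $u(X(t),z(t))$ with $\mathcal S(z(t))=e^\sigma u_{\mathcal B}(t-iy)$. This continues as long as $(X,z)\in\mathcal D$.

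Differentiate this relation in $t$ and compare with the flow of (6.10). We obtain (6.11) with
$$
f+f_1=D\mathcal S^{-1}\big[f-i(\tilde U_{\mathcal B}-\tilde U^0)(-y)\,Z^2\big].
$$
Now (6.12) follows from (6.5) and (6.13). These bounds and (6.9) hold on complex neighborhoods of radius $\frac12A^{-3/2}$ in $X$ and radius $1$ in $(z,\bar z)$. Cauchy's estimates give the remaining assertions. ∎

**Lemma 6.4.** *Consider a reference solution in which one dimer makes a loop and the other is at its saddle. Take a time interval of length at most $CA^{-1}\log^2A$ which contains the center of the loop, at distance at least $1/A$ from the ends. Suppose that on this interval $(X,z)\in\mathcal D$, and $X(t)$ stays within $A^{-8/5}$ of the reference solution. Then*
$$
\int f\,dt=a\,\delta_x+o(1),\qquad c\le|a|\le C .
$$
*Here $x\in\{-3,0,3\}$ is adjacent to the site that is singular at the lower pole, and $a$ depends only on the reference solution and rotates with its phase. Moreover*
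$$
\int|f|\,dt\le C\log^2A,\qquad\int\|f_1\|_\alpha\,dt\le CA^{-1}\log^2A,
$$
*and the bound on the $z$-derivative in Proposition 6.3 has integral $o(1)$.*

*Proof.* On the interval, $\int d^{-1}dt\le C\log^2A$ and $\int d^{-2}dt\le CA^2$. By (6.12), it only remains to compute $\int f^{\rm ref}dt$.

Move the contour from $\operatorname{Im}t=-y$ to $\operatorname{Im}t=-\pi/(2b)$. The vertical sides contribute $O(1/A)$, and the bottom side contributes $O(e^{-cA})$. The pole contributes at the site $x$ only, with modulus
$$
2\pi\exp\Big(\sigma-\frac{\pi(I+1)}{4b}\Big).
$$
The exponent is bounded, because $(I+1)/b=A\pm\frac12+O(1/A)$. ∎

## 7. Symbolic dynamics

In this section a prime denotes differentiation in $\tau=At$.

### 7.1. Homoclinic orbits

The energy of a free dimer is $I^2+2I+A^2h$, where
$$
h=A^{-2}\big(p^2+2\sqrt{I^2-p^2}\cos\phi-2I\big)=\hat p^2+2\cos\phi-2+O(1/A).
$$
Fix the total mass and energy at their values for two uncoupled reference saddles. By (6.9), the conservation laws read
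$$
\hat I_L+\hat I_R=O(A^{-3}),\qquad\hat I_L^2+\hat I_R^2+h_L+h_R=2+O(A^{-2}).
$$
Near the reference values, they determine $(\hat I_L,\hat I_R)\approx(1,-1)$ in terms of the other variables.

Replace $u_{\mathcal B}$ by $\mathcal Y(X)$ in these laws and in the dimer equations. This gives an autonomous *reduced system* in the five variables
$$
(\phi_L,\hat p_L,\phi_R,\hat p_R,\psi),\qquad\psi=\vartheta_L-\vartheta_R .
$$
On $\mathcal D$, the true equations for these variables differ from it by $O(e^{-cA})$ in $C^1$.

By (6.2) and (6.9), the reduced system is analytic uniformly in $A$. It is within $O(A^{-2})$ of the system of uncoupled dimers, and within $O(1/A)$ of
$$
\phi'=2\hat p,\qquad\hat p'=2\sin\phi,\qquad\psi'=\hat I_L-\hat I_R .
$$
The forcing is $k_+=A^{-2}u_++O(A^{-2})$ and $k_-=A^{-2}(u_{-1}+u_1)+O(A^{-2})$. Hence
$$
h_{L,R}'=\mp2A^{-2}\hat p_{L,R}\sin\Big(\psi-\frac{\phi_L}2+\frac{\phi_R}2\Big)+O(A^{-3})\,|dh_{L,R}|,\tag{7.1}
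$$
and $dh$ vanishes at the saddle.

The two saddles persist as a hyperbolic periodic orbit $\gamma$ of the reduced system, with two stable and two unstable directions. On $\gamma$ we have $\psi'=2+O(A^{-2})$ and $\dot\vartheta_R=A^2-A+1+O(1/A)$. So in one period $\vartheta_R$ advances by
$$
\pi(A-1)+O(1/A)\equiv\frac\pi2+O(1/A)\pmod{2\pi}.\tag{7.2}
$$

Take the section $\psi=0$ near $\gamma$. Use coordinates $(\xi^u,\xi^s)\in\mathbb R^2\times\mathbb R^2$ in which the local unstable and stable manifolds are $\xi^s=0$ and $\xi^u=0$. A *type* $\mathsf t$ is a choice of one dimer and one of its two loops.

**Lemma 7.1.** *For each type, the reduced system has an orbit homoclinic to $\gamma$. In the variables $(\phi,\hat p,\hat I)$ it stays within $O(A^{-2})$ of a reference solution of that type. It passes through a point $(\xi^u_{\mathsf t},0)$ and, a bounded time later, through a point of $\xi^u=0$. The transition map between these points is bounded in $C^2$, and the $uu$-block of its derivative has inverse $O(A^2)$.*

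*Proof.* This is the Poincaré–Melnikov argument, see [21, Chap. 4]. Consider a loop of the left dimer, and the section where $\phi_L$ is an odd multiple of $\pi$. Near the saddle of the right dimer, use coordinates that straighten its separatrices.

On the section, the unstable manifold of $\gamma$ is a graph over $\psi$ and the unstable coordinate of the right dimer. The stable manifold is a graph over $\psi$ and its stable coordinate. For uncoupled dimers both graphs vanish, the remaining coordinate of the left dimer being $h_L$. For the reduced system they are $O(A^{-2})$ in $C^1$.

Matching the coordinates of the right dimer therefore determines them as $O(A^{-2})$ functions of $\psi$. By (7.1), the remaining difference in $h_L$ is $A^{-2}(\mathcal M(\psi)+O(1/A))$ in $C^1$, where
$$
\mathcal M(\psi)=-2\int_{\mathbb R}\hat p\,\sin(\psi+2\tau-\phi/2)\,d\tau .
$$
The integral is along the pendulum separatrix
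$$
\hat p=\pm2\operatorname{sech}2\tau,\qquad e^{i\phi/2}=-\tanh2\tau\pm i\operatorname{sech}2\tau .
$$
Since $(e^{i\phi/2})'=i\hat pe^{i\phi/2}$, the function $\mathcal M$ is a sinusoid whose amplitude is one of
$$
2\pi\Big(\frac1{\sinh(\pi/2)}\pm\frac1{\cosh(\pi/2)}\Big).
$$
Both numbers are nonzero. A simple zero of $\mathcal M$ gives a transverse intersection, and the linearized matching equations have inverse $O(A^2)$. The right dimer is treated in the same way. ∎

### 7.2. Prescribing the kicks

We return to the true system, on the chosen level of mass and energy. Let $K_1$ be a large constant and put $m_0=\lceil\log^2A\rceil$.

A *disc of type* $\mathsf t$ is a $C^1$ family of solutions, observed at a crossing of the section and parametrized by $|\xi^u-\xi^u_{\mathsf t}|\le A^{-5}$, such that
$$
|\xi^s|+|\partial\xi^s|\le A^{-10},\qquad|\partial\vartheta_R|+|\partial t|+\|\partial z\|\le A^{K_1}.
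$$
Here $\partial=\partial/\partial\xi^u$, and $t$ is the crossing time.

**Lemma 7.2.** *Consider a disc of type $\mathsf t$ on which $\|z\|\le A^{1/6}$. Let $\mathsf t'$ be any type and let $m\in\{m_0,\dots,m_0+3\}$. Then a subfamily of the disc, after the transition of type $\mathsf t$ and $m$ further returns to the section, forms a disc of type $\mathsf t'$. The old parameter is an $e^{-cm_0}$-Lipschitz function of the new one. On the new disc*
$$
\vartheta_R=\vartheta^0+m\pi/2+o(1),
$$
*where $\vartheta^0$ does not depend on $m$.*

*Proof.* The orbits we retain stay within $O(A^{-5})$ of the homoclinic orbit, or of the local invariant manifolds of $\gamma$. So $X$ stays within $O(A^{-2})$ of reference values. By (6.12), $\|z\|$ changes by $O(\log^2A)$. These orbits therefore remain in $\mathcal D$.

By Lemma 7.1 and the inverse function theorem, the transition takes the disc to a family containing a graph over $|\xi^u|\le cA^{-7}$, on which $|\partial\xi^s|\le CA^2$. The errors $O(e^{-cA})$ are negligible here and below, because all slopes are at most a power of $A$.

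The return map of the reduced system has the form
$$
(\xi^u,\xi^s)\mapsto\big(M^u\xi^u+O(|\xi||\xi^u|),\;M^s\xi^s+O(|\xi||\xi^s|)\big),
$$
with $M^u$ uniformly expanding and $M^s$ uniformly contracting. An orbit which stays near $\gamma$ for $m$ returns has $|\xi^s_i|\le Ce^{-ci}$ and $|\xi^u_i|\le Ce^{-c(m-i)}$ at the $i$th return.

The slopes $s_i=|\partial\xi^s_i/\partial\xi^u_i|$ satisfy $s_{i+1}\le\frac12s_i+C|\xi_i^s|$, as long as $s_i|\xi_i^u|$ is small. Induction gives $s_i\le CA^2e^{-ci}$, so this condition persists and $\xi^u$ is uniformly expanded. Since $e^{-cm_0}$ is smaller than every power of $1/A$, the $m$th image covers the required ball. It satisfies the bounds on $\xi^s$, and the Lipschitz assertion follows.

Next consider the variation of $(\vartheta_R,t,z)$, with $\psi$ as the independent variable. By Proposition 6.3 and Lemma 6.4, the initial variation grows by at most a power of $A$. It is then divided by the expansion $e^{cm_0}$. The variation of the reduced variables contributes at most $A^C$ to the new slope, with $C$ independent of $K_1$. So the slope bound is reproduced if $K_1>C$.

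Finally, the four subfamilies lie within $A^Ce^{-cm_0}$ of one point of the old disc, the point whose image has $\xi^u=0$. Their orbits first follow one orbit on the stable manifold, to within $O(e^{-cm_0})$. They then follow the orbit on the unstable manifold that ends at $\xi^u_{\mathsf t'}$, to within $O(A^{-5})$. The advance of $\vartheta_R$ per return is an $O(A)$-Lipschitz function of $\xi$. So each additional return near $\gamma$ adds the angle (7.2), up to $o(1)$. ∎

Start at $t=0$ with a disc on which $z=0$, $\xi^s=0$ and $\vartheta_R=0$. Repeated use of Lemma 7.2 gives nested compact sets of solutions. We call the $j$th set *disc $j$*. Successive discs are crossed at intervals of time $\asymp A^{-1}\log^2A$. Put
$$
\mathbf F(t)=\int_0^tf\,dt\in\mathbb C^{\{-3,0,3\}}.
$$
As long as $\|z\|\le A^{1/6}$ on the discs, we have the following two facts.

**(a) The kicks can be prescribed.** Between the midpoints of two consecutive waiting periods, $X(t)$ stays within $O(A^{-2}\log^2A)$ of a reference solution. Indeed, the variables $(\phi,\hat p,\hat I)$ stay within $O(A^{-2})$, and so do the rates $\vartheta'$. Thus Lemma 6.4 applies.

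The type selects the site $x\in\{-3,0,3\}$ of the kick $a\delta_x$. By Lemma 7.2, the choice of $m$ places $\arg a$ within $\pi/4+o(1)$ of any prescribed direction.

**(b) Later choices barely change the past.** Two solutions in disc $j+1$ satisfy
$$
\|z_1(t)-z_2(t)\|_\alpha+|\mathbf F_1(t)-\mathbf F_2(t)|\le1\tag{7.3}
$$
up to the time at which they cross disc $j$.

To see this, note that their parameters on disc $i\le j$ differ by at most $e^{-cm_0(j+1-i)}$. Between discs $i-1$ and $i$, their values of $X$ at equal times then differ by at most $A^Ce^{-cm_0(j+1-i)}$. Both start with $z=0$. By Proposition 6.3 and Lemma 6.4, the $\alpha$-norm of a difference in $z$ grows by a bounded factor from one disc to the next, apart from the source due to the difference in $X$. Summing over $i$ gives (7.3).

## 8. Proof of the Theorem

Fix $A$ large, depending only on $\lambda$ and $C_0$. Consider the event that the potentials on both half lines $x\ge3$ and $x\le-3$ are good, and that $\lambda V_x\le A^{-10}$ on $\mathcal G$. These three conditions are independent, and each has positive probability. By ergodicity, almost surely some translate of $V$ belongs to this event. A translation does not affect the conclusion, so we assume that $V$ does.

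**The game.** Put $t_n=n/\lambda$, and let $\Psi_{\mathcal B}$ be the flow of (6.10) for time $1/\lambda$. On each half line, undo the changes of variables made in sect. 2, and take $\rho=\lambda^{-1/2}A^{1/8}e^{-\sigma}$. Then (5.1) becomes
$$
z^{n+1}=\Psi_{\mathcal B}(z^n)+A^{1/8}\mathbf q_{n+1}+\mathbf d_{n+1},\qquad\|\mathbf d_{n+1}\|_\alpha\le cA^{1/8}.\tag{8.1}
$$
Here $\mathbf q_{n+1}$ is supported on $\{-3,0,3\}$.

We choose the components of $\mathbf q_{n+1}$ at $\pm3$ by Theorem 5.1. We choose its component at $0$ to cancel $\Psi_{\mathcal B}(z^n)_0$. As long as the errors obey the bound in (8.1), we have $|\mathbf q_n|\le C$ and $\|z^n\|\le CA^{1/8}$.

**Realizing the moves.** We construct the discs and the states $z^n$ together. Once a disc has been constructed whose predecessor is crossed after $t_n$, choose any solution in it and put $z^n=z(t_n)$. This determines $\mathbf q_{n+1}$.

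Define a piecewise constant target $\mathbf F^*$, with $\mathbf F^*(0)=0$, which jumps by $A^{1/8}\mathbf q_{n+1}$ at time $t_{n+1}-A^{-1/2}$.

At each step of the construction, evaluate $\mathbf F^*-\mathbf F$ on any solution of the current disc, at the time it crosses the preceding disc. Use (a) to direct the next kick toward the largest component of this vector.

By (7.3) and Lemma 6.4, the delay in this information causes an error $O(\log^2A)$. So whenever $|\mathbf F^*-\mathbf F|$ exceeds a large multiple of $\log^2A$, each kick reduces it by a fixed amount. Consequently, for every solution in the later discs,
$$
|\mathbf F(t)-\mathbf F^*(t)|\le C\log^2A,
$$
except during a time $O(A^{-7/8}\log^2A)$ after each jump of $\mathbf F^*$. During that time the difference is $O(A^{1/8})$. The exceptional time is much shorter than $A^{-1/2}$.

Now take the solution that defines $z^{n+1}$. By (7.3), at time $t_n$ it is within $1$ of $z^n$ in $\alpha$-norm. By (6.11), the function
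$$
z(t)-\big(\mathbf F(t)-\mathbf F(t_n)\big)
$$
solves (6.10) on $[t_n,t_{n+1}]$ up to an error. The $\alpha$-norm of this error has integral at most
$$
C\int|\mathbf F(t)-\mathbf F(t_n)|\,dt+\int\|f_1\|_\alpha\,dt\le C\log^2A .
$$
Gronwall's inequality gives (8.1) with $\|\mathbf d_{n+1}\|_\alpha\le C\log^2A$. For large $A$ this is a legal move of the opponent.

The same estimates give $\|z\|\le CA^{1/8}\le A^{1/6}$ on every disc constructed up to that time. So Lemma 7.2 remains applicable, and the construction continues indefinitely.

**The solution.** The nested discs have a common solution $u$. By (7.3) and Proposition 6.3,
$$
\|u_{\mathcal B}(t_n)-e^{-\sigma}z^n\|_\alpha\le C\qquad\text{for all }n .
$$
Since $z^0=0$ and $\alpha>1$, we have $|u_x(0)|\le C\lambda^{-|x|}$. On $|x|\ge c\log n$, the difference $u(t_n)-e^{-\sigma}z^n$ has mass at most a negative power of $n$. Theorem 5.1 therefore gives
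$$
\sum_{|x|\ge c\log t_n}|u_x(t_n)|^2\ge c(\log\log t_n)^{-4}
$$
for infinitely many $n$. This proves Theorem 1.1. ∎
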